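\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\semi}{\mathrm{sc}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Small gaps of G$\beta$E by log-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Feng, Li and Yao that the smallest gaps of GOE, GUE and GSE, together with their locations, have a Poisson limit with an explicit intensity. Log-concavity compares the smallest gaps with gaps of order $1/n$, and the theorem then follows from a law of large numbers. No Pfaffian or kernel estimate is needed. The same proof covers the Gaussian $\beta$-ensemble for every $\beta>0$, with no cutoff at the edges of the spectrum.
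\end{abstract}

\maketitle

\section{Introduction}

A typical gap between consecutive eigenvalues of a Gaussian random matrix of size $n$ has order $1/n$, and its limit law is the classical Gaudin--Mehta distribution \cite{F,M}. The smallest gaps are shorter by a power of $n$, so weak convergence at the scale $1/n$ does not by itself describe them. In this paper we show that convexity closes the distance between the two scales.

For $\beta>0$, the Gaussian $\beta$-ensemble (G$\beta$E) consists of $n$ real points with joint density
\begin{equation}\label{density}
\frac{1}{Z_{\beta,n}}\prod_{j=1}^n e^{-\frac{\beta n}{4}\lambda_j^2}\prod_{j<l}|\lambda_l-\lambda_j|^\beta .
\end{equation}
The values $\beta=1,2,4$ give the eigenvalues of GOE, GUE and GSE. For every $\beta$, the empirical measure converges weakly in probability to the semicircle law \cite[Section 2.6]{AGZ}, whose density is
$$
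\rho_{\semi}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}.
$$
The circular $\beta$-ensemble (C$\beta$E) consists of $n$ angles with joint density
$$
\frac1{C_{\beta,n}}\prod_{j<l}|e^{\mathrm{i}\theta_l}-e^{\mathrm{i}\theta_j}|^\beta,
\qquad C_{\beta,n}=(2\pi)^n\frac{\Gamma(1+n\beta/2)}{\Gamma(1+\beta/2)^n}.
$$

The first results on the smallest gaps concern determinantal processes. Vinson \cite{V} found the limit law of the smallest gap of CUE and GUE, and Soshnikov \cite{So} treated translation invariant kernels. Ben Arous and Bourgade \cite{BB} obtained the joint Poisson limit of sizes and locations for CUE and GUE. By comparison with a two-component log-gas, Feng and Wei \cite{FW} then handled C$\beta$E for integer $\beta$, and Feng, Tian and Wei \cite{FTW} handled the sizes of the gaps for GOE. For extensions to Wigner matrices, see \cite{B,LLM}.

The closest work to ours is that of Feng, Li and Yao \cite{FLY}, who settled GSE and added the locations for GOE. They expand the Pfaffian correlation functions, transform the matrices to balance their entries, and control the terms of the expansion by kernel asymptotics and combinatorial case analysis. We work with the density \eqref{density} instead, and treat all $\beta$ at once.

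\subsection{Main results}
Let $\lambda_1<\cdots<\lambda_n$ be the ordered points of G$\beta$E, and put
$$
\Upsilon_n=\sum_{i=1}^{n-1}\delta_{\left(n^{\frac{\beta+2}{\beta+1}}(\lambda_{i+1}-\lambda_i),\ \lambda_i\right)},
\qquad
c_\beta=\frac{4\pi^2\,\Gamma(1+\beta)\,\Gamma(1+3\beta/2)}{(\beta/2)^\beta\,\Gamma(1+\beta/2)^3}.
$$
In particular, $c_1=48\pi$, $c_2=48\pi^2$ and $c_4=540\pi^2$. By a \emph{rectangle} we mean a set $A\times I$, where $A\subset(0,\infty)$ is bounded and measurable and $I\subset\R$ is an interval.

\begin{thm}\label{thm:main}
For every $\beta>0$, $\Upsilon_n$ converges in distribution to the Poisson point process $\Upsilon$ on $(0,\infty)\times\R$ with intensity
$$
\E\Upsilon(A\times I)=\nu(I)\int_A u^\beta\dd u,
\qquad
\nu(I):=\frac1{c_\beta}\int_I\big(2\pi\rho_{\semi}(x)\big)^{\beta+2}\dd x .
$$
Moreover, the numbers of points in finitely many rectangles converge jointly in distribution.
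\end{thm}

Taking $\beta=1,2,4$ and restricting the locations to $(-2+\epsilon,2-\epsilon)$ gives \cite[Theorem 1.1]{FLY}. We know of no earlier proof for other values of $\beta$. The choice $A=(0,a]$ gives the law of the $k$-th smallest gap.

\begin{cor}
Let $I$ be an interval with $\nu(I)>0$, and let $t_k(I)$ be the $k$-th smallest of the gaps $\lambda_{i+1}-\lambda_i$ with $\lambda_i\in I$. Then
$$
\Big(\frac{\nu(I)}{\beta+1}\Big)^{\frac1{\beta+1}}n^{\frac{\beta+2}{\beta+1}}\,t_k(I)
$$
converges in distribution to the law on $(0,\infty)$ with density $\frac{\beta+1}{(k-1)!}x^{k(\beta+1)-1}e^{-x^{\beta+1}}$.
\end{cor}

The proof rests on two lemmas about the normalized gaps
$$
s_i:=n(\lambda_{i+1}-\lambda_i),\qquad 1\le i\le n-1.
$$
Call a tuple of indices \emph{separated} if any two of its entries differ by at least $2$. The first lemma says that the joint density of separated gaps is nearly a multiple of $\prod u_j^\beta$ on a small cube whose size does not depend on $n$.

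\begin{lem}\label{lem:flat}
For every $k\ge1$ there are $c,C>0$, depending only on $k$ and $\beta$, such that the following holds for all $n$, all distinct $i_1,\dots,i_k$ and all $0<r\le c$.
\begin{itemize}
\item[(i)] $\PP(s_{i_1}\le r,\dots,s_{i_k}\le r)\le Cr^{k(\beta+1)}$.
\item[(ii)] If $(i_1,\dots,i_k)$ is separated, then $(s_{i_1},\dots,s_{i_k})$ has a density $h(u)\prod_{j}u_j^\beta$ with
$$
e^{-Cr}h(0)\le h(u)\le h(0),\qquad u\in[0,r]^k.
$$
\end{itemize}
\end{lem}

The second lemma is a law of large numbers at the scale $1/n$. Let $F$ be the distribution function of $\rho_{\semi}$, and define $\gamma_i\in(-2,2)$ by $F(\gamma_i)=i/n$. For each $r>0$, fix a smooth function $\varphi_r\ge0$ with compact support in $(0,r)$ and $\int\varphi_r(u)u^\beta\dd u=1$. Set
$$
T_{n,r}(I):=\frac1n\sum_{i:\,\gamma_i\in I}\varphi_r(s_i).
$$

\begin{lem}\label{lem:lln}
For every interval $I$ and every $r>0$, $T_{n,r}(I)$ converges in probability to a constant $\nu_r(I)$ as $n\to\infty$. Moreover, $\nu_r(I)\to\nu(I)$ as $r\to0$.
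\end{lem}

The number $h(0)$ depends on $n$ and on the indices, and we never compute it. It governs the gaps of size $r/n$ as well as the smallest gaps, so it cancels when the two are compared. The factorial moments of $\Upsilon_n$ thereby become moments of the bounded variables $T_{n,r}(I)$; this is done in Section \ref{sec:reduction}. In Section \ref{sec:flat} we prove Lemma \ref{lem:flat} by showing that $h$ is both log-concave and nonincreasing. In Section \ref{sec:lln} we prove Lemma \ref{lem:lln}. The usual bulk limit is used only there, without a rate, to identify a mean. The constant $c_\beta$ comes from the behavior of the Gaudin--Mehta law at $0$. This is classical for $\beta=1,2,4$, and Section \ref{sec:general} is needed only for other $\beta$.

Several ingredients are borrowed. Johnston \cite{J} used the log-concavity of the gaps to obtain tail bounds, and he reports an anonymous preprint showing that the Gaudin--Mehta density divided by $s^\beta$ is log-concave. The interlacing argument in Lemma \ref{lem:apriori} is that of Nguyen, Tao and Vu \cite{NTV}. The variance bound in Section \ref{sec:lln} is of Brascamp--Lieb type \cite{BL}, and the use of the convexity of the interaction to control averages of gaps goes back to Erd\H{o}s, Schlein and Yau \cite{ESY}.

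\bigskip

\emph{Notation.} The constant $C$ may change from line to line. Neither it nor the constants in $O(\cdot)$ depend on $n$ or on the indices of the gaps. We write $C_c(0,r)$ for the continuous functions with compact support in $(0,r)$.

\section{Preliminaries}

\subsection{Log-concave functions}
We use Pr\'ekopa's theorem \cite{P}: if $\Phi:\R^k\times\R^m\to[0,\infty)$ is log-concave, then so is $u\mapsto\int\Phi(u,y)\dd y$. We also need the following elementary fact.

\begin{lem}\label{lem:convex}
Let $U$ be a random vector in $[0,\infty)^k$ with density $Wh$. Suppose that $W\ge0$ is homogeneous of degree $D\ge 0$, and that $h:[0,\infty)^k\to[0,\infty)$ is log-concave and nonincreasing in each variable. If $\PP(\min_jU_j\ge c)\ge1/2$, then for $0<r\le c$,
$$
4^{-(D+k+1)r/c}\,h(0)\le h(u)\le h(0),\qquad u\in[0,r]^k.
$$
\end{lem}

\begin{proof}
Put $g(t)=h(t,\dots,t)$. On $[c,\infty)^k$ we have $h\le g(c)$. Hence $g(c)>0$, and on this set
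$$
h(u/2)\ge\sqrt{h(0)h(u)}\ge h(u)\sqrt{g(0)/g(c)}.
$$
Multiplying by $W$ and integrating, we get
$$
2^{D+k}=\int_{[0,\infty)^k} W(u)h(u/2)\dd u\ge\frac12\sqrt{g(0)/g(c)}.
$$
Thus $g(c)\ge4^{-(D+k+1)}g(0)$. Finally, $g(0)\ge h(u)\ge g(r)\ge g(0)^{1-r/c}g(c)^{r/c}$ on $[0,r]^k$.
\end{proof}

\subsection{The tridiagonal model}\label{sec:tri}
Let $H$ be the symmetric tridiagonal $n\times n$ matrix with independent entries $H_{jj}\sim N(0,2/(\beta n))$ and $H_{j,j+1}\sim\chi_{(n-j)\beta}/\sqrt{\beta n}$. By Dumitriu and Edelman \cite[Theorem 2.12]{DE}, its eigenvalues have density \eqref{density}. Moreover, the absolute values of the first coordinates of its unit eigenvectors, listed by increasing eigenvalue, are distributed as a vector of $n$ independent $\chi_\beta$ variables normalized to length one. Deleting the first row and column of $H$ leaves a multiple of the model of size $n-1$.

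\subsection{Classical locations}
Fix an interval $I$ and $\eta>0$. Let $B_n$ be the set of indices $i$ such that $|i/n-F(a)|\le\eta$ for some finite endpoint $a$ of $I$. Then
\begin{equation}\label{loc}
|B_n|\le4\eta n+2,\qquad
\PP\big(\one[\lambda_i\in I]=\one[\gamma_i\in I]\text{ for all }i\notin B_n\big)\to1 .
\end{equation}
Indeed, by the semicircle law, with probability tending to one the number of eigenvalues below $a$ is within $\eta n$ of $nF(a)$. In that case $\lambda_i$ and $\gamma_i$ lie on the same side of $a$ for all $i\notin B_n$.

\subsection{The bulk limit}
For each fixed $x\in(-2,2)$, the point process
\begin{equation}\label{bulk}
\big\{2\pi n\rho_{\semi}(x)(\lambda_i-x):1\le i\le n\big\}
\end{equation}
converges in distribution to $\Sine$, a simple stationary point process of intensity $1/(2\pi)$ which does not depend on $x$ \cite[Theorem 1 and Section 2.2]{VV}. For $\beta=1,2,4$ this is the classical bulk process of Dyson, Gaudin and Mehta \cite{F,M}.

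For a locally finite set $X\subset\R$, $f\in C_c(0,\infty)$ and $L>0$, put
$$
Y(X;f,L)=\sum_{y\in X\cap[0,L]}f(y^+-y),
$$
where $y^+$ is the next point of $X$ after $y$, and the term is $0$ if there is none. By stationarity, $\E Y(\Sine;f,L)=L\int f\dd G$ for a measure $G$ on $(0,\infty)$; here $2\pi G$ is the law of a typical gap of $\Sine$. The points that contribute to $Y$ are at least $\min\operatorname{supp}f$ apart, so $Y$ is bounded uniformly in $X$. It is also vaguely continuous at every simple configuration that avoids $0$ and $L$. Therefore
\begin{equation}\label{gapconv}
\E Y(X_n;f,L)\to L\int f\dd G\qquad\text{whenever $X_n\to\Sine$ in distribution.}
\end{equation}

The only property of $G$ that we need is that, as $r\to0$,
\begin{equation}\label{origin}
\int f\dd G=\frac{1+o(1)}{c_\beta}\int f(u)u^\beta\dd u
\qquad\text{uniformly in }0\le f\in C_c(0,r).
\end{equation}
For $\beta=1,2,4$, the measure $G$ has density $(2\pi)^{-2}p_\beta(u/2\pi)$, where $p_\beta$ is the Gaudin--Mehta density with mean one. So \eqref{origin} follows from the first terms of the classical expansions at $s=0$ \cite[Chapter 8]{F},
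$$
p_1(s)\sim\frac{\pi^2}{6}s,\qquad p_2(s)\sim\frac{\pi^2}{3}s^2,\qquad p_4(s)\sim\frac{16\pi^4}{135}s^4 .
$$
A proof of \eqref{origin} for all $\beta>0$ is given in Section \ref{sec:general}.

\section{Reduction to the main lemmas}\label{sec:reduction}

In this section we deduce Theorem \ref{thm:main} from Lemmas \ref{lem:flat} and \ref{lem:lln}. Put $\ell_n=n^{-1/(\beta+1)}$, so that the points of $\Upsilon_n$ are $(s_i/\ell_n,\lambda_i)$. Let $\widetilde\Upsilon_n$ be the process with points $(s_i/\ell_n,\gamma_i)$. For a rectangle $A\times I$, Lemma \ref{lem:flat}(i) gives $\PP(s_i\in\ell_nA)\le C/n$. Hence, by \eqref{loc},
$$
\limsup_{n\to\infty}\PP\big(\Upsilon_n(A\times I)\ne\widetilde\Upsilon_n(A\times I)\big)\le4C\eta .
$$
Since $\eta$ is arbitrary, it suffices to treat $\widetilde\Upsilon_n$.

Let $A_1\times I_1,\dots,A_k\times I_k$ be rectangles, possibly with repetitions, and put
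$$
m=\prod_{j=1}^k\int_{A_j}u^\beta\dd u,\qquad
M_n=\sum_{\substack{i_1,\dots,i_k\text{ distinct}\\ \gamma_{i_j}\in I_j\text{ for all }j}}\PP\big(s_{i_j}\in\ell_nA_j\text{ for all }j\big).
$$
We will show that
\begin{equation}\label{moments}
M_n\to m\prod_{j=1}^k\nu(I_j).
\end{equation}
Every joint factorial moment of the counts of $\widetilde\Upsilon_n$ in disjoint rectangles has the form $M_n$. By the method of moments, \eqref{moments} implies that these counts converge to independent Poisson variables with the required means. This gives the convergence of the point processes \cite[Chapter 4]{K}, and so the theorem.

Fix $0<r\le c$, and take $n$ so large that $\ell_nA_j\subset(0,r)$ for all $j$. Let $(i_1,\dots,i_k)$ be separated. By Lemma \ref{lem:flat}(ii) and $\ell_n^{\beta+1}=1/n$, there are $\alpha,\alpha'\in[e^{-Cr},1]$ such that
$$
\PP\big(s_{i_j}\in\ell_nA_j\text{ for all }j\big)=\alpha\,h(0)\,mn^{-k},
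\qquad
\E\prod_{j=1}^k\varphi_r(s_{i_j})=\alpha'h(0).
$$
Thus the probability equals $mn^{-k}\,\E\prod_j\varphi_r(s_{i_j})$ up to a factor in $[e^{-Cr},e^{Cr}]$.

Only $O(n^{k-1})$ tuples are not separated. Each contributes $O(n^{-k})$ to $M_n$ by Lemma \ref{lem:flat}(i), and $O(n^{-k})$ to $\E\prod_jT_{n,r}(I_j)$ because $\varphi_r$ is bounded. Summing over all tuples, we obtain
$$
e^{-Cr}m\,\E\prod_{j=1}^kT_{n,r}(I_j)-o(1)\le M_n\le e^{Cr}m\,\E\prod_{j=1}^kT_{n,r}(I_j)+o(1).
$$
Since $0\le T_{n,r}\le\max\varphi_r$, Lemma \ref{lem:lln} shows that the expectation tends to $\prod_j\nu_r(I_j)$. The constant $C$ does not depend on $r$, so letting $n\to\infty$ and then $r\to0$ proves \eqref{moments}. \qed

\section{Estimates of the joint density of gaps}\label{sec:flat}

In this section we prove Lemma \ref{lem:flat} by checking the hypotheses of Lemma \ref{lem:convex}.

\subsection{A rough lower bound}

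\begin{lem}\label{lem:apriori}
We have $\sup_{n\ge2}\max_{i<n}\PP(s_i\le c)\to0$ as $c\to0$.
\end{lem}

\begin{proof}
Let $H'$ be the matrix $H$ of Section \ref{sec:tri} with its first row and column deleted, and let $\mu_i$ be its $i$-th smallest eigenvalue. Take a unit eigenvector $v=(v_1,v')$ of $H$ for $\lambda_i$, and a unit eigenvector $w$ of $H'$ for $\mu_i$. The last $n-1$ rows of $Hv=\lambda_iv$ read $H_{12}v_1e_1+H'v'=\lambda_iv'$. Pairing with $w$ gives
$$
H_{12}v_1w_1=(\lambda_i-\mu_i)\langle w,v'\rangle .
$$
By Cauchy interlacing, $\lambda_i\le\mu_i\le\lambda_{i+1}$. Hence
$$
s_i\ge H_{12}\cdot\sqrt n|v_1|\cdot\sqrt n|w_1| .
$$
By Section \ref{sec:tri}, each of the three factors is almost surely positive and has a law that does not depend on $i$. As $n\to\infty$, they converge in distribution to $1$, $\chi_\beta/\sqrt\beta$ and $\chi_\beta/\sqrt\beta$ respectively. So each factor is tight in $(0,\infty)$, and the lemma follows.
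\end{proof}

\subsection{Log-concavity and monotonicity}
In the variables $x_j=n\lambda_j$ we have $s_i=x_{i+1}-x_i$, and the ordered points have density
\begin{equation}\label{ordered}
p(x)=\mathrm{const}\cdot\one[x_1\le\dots\le x_n]\prod_je^{-\beta x_j^2/(4n)}\prod_{j<l}(x_l-x_j)^\beta .
\end{equation}
Every factor is log-concave on the convex set $\{x_1\le\dots\le x_n\}$.

Fix a set $K\subset\{1,\dots,n-1\}$ of $k$ indices and write $s_K=(s_i)_{i\in K}$. Joining $i$ to $i+1$ for each $i\in K$ divides $\{1,\dots,n\}$ into blocks of consecutive integers. Put
$$
W(u)=\prod_{\substack{j<l\\ \text{in the same block}}}(u_j+\dots+u_{l-1})^\beta,\qquad u\in[0,\infty)^K .
$$
This function is homogeneous of a degree $D$ with $k\beta\le D\le k^2\beta$. If the indices in $K$ are separated, then $W(u)=\prod_{i\in K}u_i^\beta$.

\begin{lem}\label{lem:mono}
The vector $s_K$ has density $Wh$, where $h:[0,\infty)^K\to[0,\infty)$ is log-concave and nonincreasing in each variable.
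\end{lem}

\begin{proof}
Let $\Phi$ be obtained from \eqref{ordered} by omitting the factors $(x_l-x_j)^\beta$ with $j,l$ in the same block. Then $p(x)=W(s_K)\Phi(x)$, and $\Phi$ is log-concave. In the linear coordinates $(x_1,s_1,\dots,s_{n-1})$, the density of $s_K$ is $Wh$ with
$$
h(u)=\int\Phi\big|_{s_K=u}\dd x_1\prod_{i\notin K}\mathrm{d}s_i .
$$
This integral is finite by Gaussian decay, and $h$ is log-concave by Pr\'ekopa's theorem.

To prove monotonicity, we shrink one gap while keeping the center of mass of its block fixed. Let $i\in K$, and let $\{a,\dots,b\}$ be the block containing $i$ and $i+1$. Define $z\in\R^n$ by
$$
z_j=\frac1{i-a+1}\quad(a\le j\le i),\qquad z_j=-\frac1{b-i}\quad(i<j\le b),\qquad z_j=0\quad\text{otherwise}.
$$
For $t\ge0$, the translation $x\mapsto x+tz$ lowers $s_i$ by $\kappa t$, where $\kappa=z_i-z_{i+1}>0$. It raises the gaps $s_{a-1}$ and $s_b$ if they exist, and their indices are not in $K$. All other gaps are unchanged.

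Suppose that $\Phi(x)>0$ and $0\le t\le s_i/\kappa$. Then $x+tz$ is ordered, the moving points stay in $[x_a,x_b]$, and
$$
\log\Phi(x+tz)=\mathrm{const}+\sum_{j=a}^b\psi(x_j+tz_j),\qquad
\psi(y)=-\frac{\beta y^2}{4n}+\beta\sum_{l\notin\{a,\dots,b\}}\log|y-x_l| .
$$
The function $\psi$ is smooth and concave on $[x_a,x_b]$. The derivative of the first sum in $t$ is the average of $\psi'$ over the points with $a\le j\le i$, minus its average over the points with $i<j\le b$. This is nonnegative because $\psi'$ decreases. Thus $\Phi(x+tz)\ge\Phi(x)$, which is trivially true also when $\Phi(x)=0$. Integrating over $x_1$ and the gaps outside $K$, on which the map acts as a translation, gives $h(u-\kappa te_i)\ge h(u)$ for $0\le\kappa t\le u_i$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:flat}}
By Lemma \ref{lem:apriori}, choose $c>0$ such that $\PP(s_i\le c)\le1/(2k)$ for all $n$ and $i$. Let $K=\{i_1,\dots,i_k\}$. By a union bound and Lemma \ref{lem:mono}, Lemma \ref{lem:convex} applies to $U=s_K$. Since $D\le k^2\beta$, this proves (ii). Taking $r=c$ in Lemma \ref{lem:convex} also gives $h(0)\int_{[0,c]^k}W\le4^{D+k+1}$. Hence, by homogeneity,
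$$
\PP\big(s_K\in[0,r]^k\big)\le h(0)\int_{[0,r]^k}W\le4^{D+k+1}(r/c)^{D+k}.
$$
Since $r\le c$ and $k\beta\le D\le k^2\beta$, this proves (i). \qed

\section{Estimates of the averages of gaps}\label{sec:lln}

In this section we prove Lemma \ref{lem:lln}. Neither $T_{n,r}(I)$ nor $\nu(I)$ changes if $I$ is replaced by $I\cap(-2,2)$, so we assume $I\subset(-2,2)$. Fix $r$, and write $\varphi=\varphi_r$, $J=\{i:\gamma_i\in I\}$ and $S=\sum_{i\in J}\varphi(s_i)=nT_{n,r}(I)$.

\subsection{The variance}
Choose $t_0,M>0$ such that $t_0u^2|\varphi''(u)|\le\beta/2$ and $u^2\varphi'(u)^2\le M\beta$ for all $u>0$. The function
$$
(t,u)\mapsto\beta\log u+t\varphi(u)-Mt^2
$$
is concave on $(-t_0,t_0)\times(0,\infty)$, because its Hessian has negative diagonal entries and determinant at least $M\beta/u^2-\varphi'(u)^2\ge0$. The density \eqref{ordered} is $\prod_{i\in J}s_i^\beta$ times a log-concave function. Hence $p(x)\exp(tS-M|J|t^2)$ is jointly log-concave in $(t,x)$ for $|t|<t_0$. By Pr\'ekopa's theorem, $\log\E e^{tS}-M|J|t^2$ is concave on $(-t_0,t_0)$. As $S$ is bounded, we may differentiate twice at $t=0$ to get $\operatorname{Var}S\le2M|J|$. Thus
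\begin{equation}\label{var}
\operatorname{Var}T_{n,r}(I)\le2M/n .
\end{equation}

\subsection{The mean}
For $x\in I$, put $\sigma(x)=2\pi\rho_{\semi}(x)\in(0,2]$ and
$$
Y_n(x)=\sum_{i=1}^{n-1}\varphi(s_i)\one[x\le\lambda_i\le x+1/n].
$$
The number of nonzero terms is bounded uniformly in $n$ and $x$. If $X_n$ denotes the process \eqref{bulk}, then $Y_n(x)=Y(X_n;\varphi(\cdot/\sigma(x)),\sigma(x))$. By \eqref{gapconv} and bounded convergence,
$$
\E\int_IY_n(x)\dd x\to\nu_r(I):=\int_I\sigma(x)\int\varphi\big(u/\sigma(x)\big)\,G(\mathrm{d}u)\dd x .
$$
On the other hand,
$$
\int_IY_n(x)\dd x=\frac1n\sum_{i=1}^{n-1}\varphi(s_i)\one[\lambda_i\in I]+O(1/n),
$$
since the error comes only from the boundedly many nonzero terms with $\lambda_i$ within $1/n$ of an endpoint of $I$. By \eqref{loc}, with $\eta$ arbitrarily small, replacing $\one[\lambda_i\in I]$ by $\one[\gamma_i\in I]$ changes the expectation of the right side by $o(1)$. Hence $\E T_{n,r}(I)\to\nu_r(I)$, and \eqref{var} gives convergence in probability.

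Finally, $\varphi(\cdot/\sigma(x))$ belongs to $C_c(0,2r)$, and $\int\varphi(u/\sigma(x))u^\beta\dd u=\sigma(x)^{\beta+1}$. So \eqref{origin} yields
$$
\lim_{r\to0}\nu_r(I)=\frac1{c_\beta}\int_I\sigma(x)^{\beta+2}\dd x=\nu(I).
$$
This proves Lemma \ref{lem:lln} whenever \eqref{origin} holds. In particular, the proof of Theorem \ref{thm:main} is complete for $\beta=1,2,4$. \qed

\section{The case of general $\beta$}\label{sec:general}

It remains to prove \eqref{origin} for arbitrary $\beta>0$. Let $\theta_1,\dots,\theta_n$ be sampled from C$\beta$E with $n\ge3$. The stationary process $X_n=\{n(\theta_j+2\pi l):1\le j\le n,\ l\in\mathbb Z\}$ converges in distribution \cite{KS}, and its limit is $\Sine$ \cite{N,VV2}.

Rotate a pair of consecutive angles to $\pm\alpha$, where $\alpha=u/(2n)$. This gives
$$
\E Y(X_n;f,1)=\int f(u)u^\beta h_n(u)\dd u,
$$
where $h_n(u)=0$ for $\alpha\ge\pi$, and otherwise
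$$
h_n(u)=\frac{1-1/n}{n^\beta C_{\beta,n}}\Big(\frac{\sin\alpha}{\alpha}\Big)^\beta
\int_{[\alpha,2\pi-\alpha]^{n-2}}\prod_{j}(2\cos\alpha-2\cos\theta_j)^\beta\prod_{j<l}|e^{\mathrm{i}\theta_l}-e^{\mathrm{i}\theta_j}|^\beta\dd\theta .
$$
The function $h_n$ is nonincreasing, since the prefactor, the integrand and the domain all decrease with $\alpha$. After ordering the $\theta_j$, the integrand is a product of the $\beta$-th powers of $2\sin\frac{\theta_j\pm\alpha}2$ and $2\sin\frac{\theta_l-\theta_j}2$. Both $\sin t$ and $(\sin t)/t$ are log-concave on $(0,\pi)$, so $h_n$ is log-concave by Pr\'ekopa's theorem.

We compute $h_n(0)$ as in \cite[Section 2]{FW}. Write $\Gamma_j=\Gamma(1+j\beta/2)$. By the Morris integral \cite[(4.4)]{F}, the integral at $\alpha=0$ equals $C_{\beta,n-2}\prod_{j=0}^{n-3}\Gamma_j\Gamma_{j+4}/\Gamma_{j+2}^2$. The product telescopes, and $\Gamma_{n+1}/\Gamma_{n-1}\sim(n\beta/2)^\beta$, so
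$$
h_n(0)=\frac{1-1/n}{4\pi^2}\cdot\frac{\Gamma_1^3}{\Gamma_2\Gamma_3}\cdot\frac{\Gamma_{n+1}}{n^\beta\,\Gamma_{n-1}}\longrightarrow\frac1{c_\beta}.
$$

Since $X_n$ has intensity $1/(2\pi)$, the function $2\pi u^\beta h_n(u)$ is a probability density. As $h_n\le h_n(0)=O(1)$, there is $c>0$ independent of $n$ for which it gives mass at least $1/2$ to $[c,\infty)$. By Lemma \ref{lem:convex}, $e^{-Cr}h_n(0)\le h_n\le h_n(0)$ on $[0,r]$ for all $r\le c$. Letting $n\to\infty$ and using \eqref{gapconv}, we obtain
$$
\frac{e^{-Cr}}{c_\beta}\int f(u)u^\beta\dd u\le\int f\dd G\le\frac1{c_\beta}\int f(u)u^\beta\dd u,\qquad0\le f\in C_c(0,r).
$$
This proves \eqref{origin}, and with it Theorem \ref{thm:main}, for every $\beta>0$. \qed

\begin{thebibliography}{99}

\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

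\bibitem{BB} G. Ben Arous and P. Bourgade, Extreme gaps between eigenvalues of random matrices, \emph{Ann. Probab.} 41 (2013), 2648--2681.

\bibitem{B} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} 24 (2022), 2823--2873.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles, \emph{J. Math. Phys.} 43 (2002), 5830--5847.

\bibitem{ESY} L. Erd\H{o}s, B. Schlein and H.-T. Yau, Universality of random matrices and local relaxation flow, \emph{Invent. Math.} 185 (2011), 75--119.

\bibitem{FLY} R. Feng, J. Li and D. Yao, Small gaps of GSE, arXiv:2409.03324.

\bibitem{FTW} R. Feng, G. Tian and D. Wei, Small gaps of GOE, \emph{Geom. Funct. Anal.} 29 (2019), 1794--1827.

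\bibitem{FW} R. Feng and D. Wei, Small gaps of circular $\beta$-ensemble, \emph{Ann. Probab.} 49 (2021), 997--1032.

\bibitem{F} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton University Press, 2010.

\bibitem{J} S. G. G. Johnston, Log-concavity and concentration bounds for $\beta$-ensemble gaps, arXiv:2601.04869.

\bibitem{K} O. Kallenberg, \emph{Random Measures}, 3rd ed., Akademie-Verlag, 1983.

\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, \emph{Duke Math. J.} 146 (2009), 361--399.

\bibitem{LLM} B. Landon, P. Lopatto and J. Marcinek, Comparison theorem for some extremal eigenvalue statistics, \emph{Ann. Probab.} 48 (2020), 2894--2919.

\bibitem{M} M. L. Mehta, \emph{Random Matrices}, 3rd ed., Elsevier, 2004.

\bibitem{N} F. Nakano, Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble, \emph{J. Stat. Phys.} 156 (2014), 66--93.

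\bibitem{NTV} H. Nguyen, T. Tao and V. Vu, Random matrices: tail bounds for gaps between eigenvalues, \emph{Probab. Theory Related Fields} 167 (2017), 777--816.

\bibitem{P} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem{So} A. Soshnikov, Statistics of extreme spacing in determinantal random point processes, \emph{Mosc. Math. J.} 5 (2005), 705--719.

\bibitem{VV} B. Valk\'o and B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, \emph{Invent. Math.} 177 (2009), 463--508.

\bibitem{VV2} B. Valk\'o and B. Vir\'ag, The $\Sine$ operator, \emph{Invent. Math.} 209 (2017), 275--327.

\bibitem{V} J. Vinson, \emph{Closest spacing of eigenvalues}, Ph.D. thesis, Princeton University, 2001.

\end{thebibliography}

\end{document}
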